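\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\newcommand{\sd}{\langle s\rangle}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\pf}{\noindent\textsl{Proof: }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{theo}{\textsc{Theorem}}[section]
\newtheorem{pro}[theo]{\textsc{Proposition}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\newtheorem{cor}[theo]{\textsc{Corollary}}
\newtheorem{defi}[theo]{\textsc{Definition}}
\newtheorem{rem}[theo]{\textsc{Remark}}

\begin{document}
\title{\bf\Large Fission and Conical Contact of\\ Rotating Self-gravitating Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
We prove that a connected family of uniformly rotating, self-gravitating
figures of equilibrium can pass from one body to several. For the homogeneous
liquid and for every polytrope of index $n<5$, and for every sufficiently large
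$m$, such a family joins an axisymmetric ring to $m$ widely separated stars.
It contains a figure made of $m$ stars which fill their Roche lobes and touch
at exactly $m$ conical points. For the liquid the cones have half-angle
$\arctan\sqrt2$, and the gravitational potential is not of class $C^{1,1}$.

\medskip
\noindent{\small{\bf AMS Classification:} 35R35, 35Q85, 76U05, 47H10.}\\
{\small{\bf Keywords:} free boundary, rotating star, fission, Dyson ring,
Roche lobe, singularity, unstable problem}

\section{Introduction}
A self-gravitating fluid in rigid rotation about the $z$-axis is described by
the free boundary problem
\begin{equation}\label{eq}
\begin{gathered}
\rho=f(H/\Lambda)\,\chi_D,\qquad
H=\frac1{4\pi|x|}*\rho+\frac\lambda2 r^2-\kappa,\\
H>0\ \hbox{ in }D,\qquad H=0\ \hbox{ on }\partial D .
\end{gathered}
\end{equation}
Here $\rho$ is the density, $r$ the distance to the axis and $\sqrt\lambda$
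the angular velocity, while $\Lambda>0$ and $\kappa$ are constants. We take
$f(t)=t^n$ for $t>0$ and $f(t)=0$ for $t\le0$. The case $n>0$ is a polytropic
gas. The case $n=0$ is the homogeneous liquid, for which
$\Delta H=2\lambda-\chi_D$ is a version of the unstable obstacle problem.

Can a continuous series of equilibria lead from a single mass to detached
masses? This is the equilibrium form of the \emph{fission problem}. It goes
back to Thomson--Tait \cite{TT} and Poincar\'e \cite{P}, who had in mind an
ellipsoid dividing in two. The question arises equally for rings. Dyson
\cite{D} found that thin rings are unstable to beading, and
Chandrasekhar--Fermi \cite{CF} computed the critical wavelength of a liquid
cylinder. Numerically, Eriguchi, Hachisu and Sugimoto \cite{EHS} followed
dumb-bells towards a binary. The computations of Eriguchi--Hachisu \cite{EH}
suggest that a polygon of four or more bodies merges into a ring as the bodies
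approach each other.

The rigorous theory covers the two ends of such a series separately.
Lichtenstein \cite{L} treated thin liquid rings and distant liquid binaries.
Systems of widely separated gaseous stars were obtained by McCann \cite{M} and
Campos--del Pino--Dolbeault \cite{CPD}; see also Jang--Seok \cite{JS} and Chen
\cite{C}. Strauss--Wu \cite{SW} constructed global continua of axisymmetric,
differentially rotating stars, but their theorem does not detect a change of
topology. Caffarelli--Friedman \cite{CaF} and Chanillo--Weiss \cite{CW} studied
which boundary singularities axisymmetric stars may have. As far as we know,
neither a family of solutions of (\ref{eq}) that splits nor a system of stars
in point contact has been proved to exist for any $n$.

Here we construct both, for all $0\le n<5$. This is the whole range in which
non-rotating stars have finite radius. For every $m\ge m_0(n)$ there is a
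connected set of equilibria which leaves an axisymmetric ring near the critical
wavelength and extends to $m$ spherical stars infinitely far apart (Theorem
\ref{main}). Each member is a regular solid torus, or $m$ regular detached
bodies, or a necklace of $m$ bodies touching at $m$ conical points. All three
types occur, and we determine the singularity of the necklace (Corollary
\ref{contact}). The number $m_0$ is not explicit. The division of an ellipsoid
into two bodies is not covered and remains open.

The method comes from Andersson--Weiss \cite{AW}. They obtained a cross-shaped
singularity for $\Delta u=-\chi_{\{u>0\}}$ from Schauder's theorem, by letting
the operator choose a constant so that a given point lies on the zero level.
Such an argument is insensitive to instability and needs no regularity of the
free boundary, so it can be carried through a change of topology. Problem
(\ref{eq}) has two free constants, $\kappa$ and $\lambda$, and we use them to
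put two given points on the zero level. The same normalisation underlies
Hachisu's numerical scheme \cite{H}. To obtain a self-map of a convex set we
add an artificial core and artificial walls, and most of the work consists in
showing that they play no role at fixed points. For this we use moving planes
for potentials (cf. \cite{F}) and the long-wave instability of a filament.

Our analysis of the liquid cone follows the idea of
Andersson--Shahgholian--Weiss \cite{ASW}, who track the quadratic part of a
solution across scales and who identified this cone in the model problem. A
related planar result is due to Huang--Tong--Zheng \cite{HTZ}, who used a fixed
point argument in a monotone class to construct $m$-fold vortex patches with
corners for $m\ge12$.

\section{Notation}
We fix $n\in[0,5)$ and write $N(x)=1/(4\pi|x|)$ and $U_\rho=N*\rho$.
Cylindrical coordinates are $(r,\theta,z)$. For an integer $m\ge3$ and $L>0$
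we put
\[
R=mL/\pi,\qquad s=R\theta,\qquad y=(y_1,y_2)=(r-R,z),\qquad
\sd=\mathrm{dist}(s,2L\Z).
\]
We always assume $R\ge10$. The \emph{tube} is the set $\{|y|\le2\}$, and
$x^\pm$ are the points $s=0$, $y=(\pm1,0)$. A function is \emph{ordered} if it
depends only on $\sd$, $y_1$ and $|y_2|$, and is non-increasing in $\sd$ and in
$|y_2|$.

In the \emph{straight case} $R=\infty$, the variables $(s,y)$ are Cartesian
coordinates and $L\in[0,\infty]$. We then set $\sd=0$ if $L=0$ and $\sd=|s|$ if
$L=\infty$. For bounded $\rho$ supported in the tube, the potential is replaced
by the absolutely convergent integral
\[
V_\rho(x)=\int\big(N(x-x')-N(x^+-x')\big)\rho(x')\,dx' .
\]
The letters $c$ and $C$ denote positive constants that may change from line to
line.

\section{Preliminaries}
\begin{defi}[Figure of equilibrium]
A figure of equilibrium is a solution of (\ref{eq}) with $\lambda>0$ and with
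$D\subset\R^3$ bounded, open and non-empty. A point of $\partial D$ is singular
if $\nabla H=0$ there. The figure is regular if it has no singular point.
\end{defi}

\begin{rem}\label{scale}
The pressure $p=\rho H/(n+1)$ is Lipschitz in $\R^3$ and satisfies
$\nabla p=\rho\nabla H$, which is Euler's equation in the rotating frame. A
regular figure has a $C^{1,\alpha}$ boundary. For $n>0$ we have
$p=\frac{\Lambda}{n+1}\rho^{1+1/n}$, and the dilation
$\rho\mapsto\rho(\sqrt\Lambda\,\cdot)$ normalises $\Lambda$ to $1$. For
$n\ne3$, the scaling $\rho\mapsto\alpha^n\rho(\alpha^{(n-1)/2}\,\cdot)$ then
normalises the mass. So the families below can be rescaled continuously to have
one equation of state and, if $n\ne3$, one total mass.
\end{rem}

We use the following known results.

\begin{theo}[Continuation]\label{cont}
1) {\rm(Browder \cite{B})} Let $X$ be a non-empty closed convex subset of a
Banach space, and let $T:[L_0,L_1]\times X\to X$ be continuous with relatively
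compact range. Then $\{(L,u):T(L,u)=u\}$ contains a compact connected set
meeting both $\{L=L_0\}$ and $\{L=L_1\}$.\\
2) {\rm(see \cite{A})} Let $Y_1,Y_2$ be disjoint non-empty closed subsets of a
compact connected metric space $Y$. Then $Y\setminus(Y_1\cup Y_2)$ has a
connected subset whose closure meets both $Y_1$ and $Y_2$.
\end{theo}

\begin{theo}[Liouville theorem]\label{liou}
For $0<n<5$ there is no solution of $-\Delta w=w^n$ in $\R^3$ with
$0\le w\le1=w(0)$.
\end{theo}
For $n>1$ this is due to Gidas--Spruck \cite{GS}. For $n\le1$ we have
$-\Delta w\ge w$, and it suffices to test with the first Dirichlet
eigenfunction of a large ball.

The first lemma fixes the size $\delta$ of the artificial core.

\begin{lem}[Potential near the centre]\label{core}
There are absolute constants $\delta\in(0,\frac12)$ and $c_0>0$ with the
following property. In the straight case, let $0\le\rho\le1$ be a
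non-increasing function of $\sd$ and of $|y|$ which vanishes for $|y|>1$. Put
$M=\int_{\{|s|<1\}}\rho$. Then
\[
c_0M\le V_\rho\le M^{1/2}/c_0\qquad\hbox{in }\{|s|\le\delta,\ |y|\le1/2\}.
\]
\end{lem}
\pf Every slab $\{|s-s_0|<1\}$ carries mass at most $2M$. This follows from
monotonicity if $L\ge1$, and by counting periods if $L<1$. The upper bound
follows from the Cauchy--Schwarz inequality in $\{|s'|<3\}$, the decay
$O(|s'|^{-2})$ of the kernel elsewhere, and $M\le2\pi$.

Each slice $\rho(s',\cdot)$ is a superposition of uniform discs $\{|y|<b\}$
with $b\le1$. Let $\phi_b(s,|y|)$ be the potential of such a disc of unit mass
placed at $s=0$, and let $\phi_0=N$. By reflection, $\phi_b$ is strictly
decreasing in $|y|$. For $|y|=\frac12$ and $|y|=1$ it is continuous in
$(b,s)\in[0,1]\times\R$, and $|\partial_s\phi_b|\le s^{-2}$. Thus
$\phi_b(s,\frac12)-\phi_b(s,1)$ is positive, and at least $2c_0$ for
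$|s|\le1$. Hence $V_\rho(0,y)\ge2c_0M$ for $|y|=\frac12$. For these $y$,
\[
|V_\rho(s,y)-V_\rho(0,y)|\le2M\sum_{k\in\Z}\ \sup_{b,\ |s'-2k|\le1}
|\phi_b(s'-s,\tfrac12)-\phi_b(s',\tfrac12)| .
\]
The sum tends to $0$ with $s$ by dominated convergence. This determines
$\delta$, and the lower bound follows because $V_\rho$ decreases in $|y|$.
\epf

The next two lemmas are needed only for the liquid.

\begin{lem}[Quadratic part]\label{quad}
Let $-\Delta u=g$ in $B_1\subset\R^3$, with $|g|\le2$, $|u|\le K_0$ and
$\nabla u(0)=0$. For $t\ge0$ let $2A(t)$ be the Hessian at $0$ of
$u-N*(g\chi_{B_{e^{-t}}})$. Then $A$ is trace-free and Lipschitz, and
\begin{equation}\label{ode}
\dot A(t)=\frac1{8\pi}\int_{S^2}(3\sigma\otimes\sigma-I)\,
g(e^{-t}\sigma)\,d\sigma\quad\hbox{for a.e. }t .
\end{equation}
There is $K=K(K_0)\ge1$ such that, for $t\ge1$ and $|\xi|\le e^{-t}$,
\begin{equation}\label{exp}
|\nabla u(\xi)-2A(t)\xi|\le Ke^{-t},\qquad
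|u(\xi)-u(0)-\xi\cdot A(t)\xi|\le Ke^{-2t}.
\end{equation}
\end{lem}
\pf We have $2A(t)=2A(0)+\int_{B_1\setminus B_{e^{-t}}}g\,D^2N$, which gives
(\ref{ode}). Let $d=e^{-t}$ and $w=u-N*(g\chi_{B_{2d}})$. In $B_d$ we have
$|\nabla u-\nabla w|\le Cd$ and $|D^3w|\le C/d$. Also
$|D^2w(0)-2A(t)|\le C$. Taylor's formula for $\nabla w$ gives the first
estimate, and integration gives the second.
\epf

\begin{lem}[Stability of the cone]\label{cone}
There are $a_0,\nu_0>0$, depending only on $K$, with the following property. In
Lemma \ref{quad} let $g-\chi_{\{u>0\}}$ be constant, and let $u$ be even in
$\xi_1$ and in $\xi_3$, so that $A=\diag(2a,-a-b,-a+b)$. Suppose that for some
$t_1\ge1$
\[
a(t_1)\ge a_0,\qquad|b(t_1)|<\nu_0a(t_1),\qquad|u(0)|\le e^{-2t_1}.
\]
Then $A_{11}\ge K$ and $A_{22},A_{33}\le-K$ for all $t\ge t_1$. If $u(0)=0$,
then $A(t)/t\to\gamma\,\diag(2,-1,-1)$ as $t\to\infty$, where
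$\gamma=1/(6\sqrt3)$.
\end{lem}
\pf Put $\nu=b/a$ and $\epsilon=(K+|u(0)|e^{2t})/a$. Suppose that $a>0$ and
$|\nu|\le\frac12$. If $\varphi$ is the angle about the first axis, the set
$\Sigma=\{\sigma\in S^2:\sigma\cdot A\sigma>0\}$ is given by
\[
|\sigma_1|>\Big(\frac{1+\nu\cos2\varphi}{3+\nu\cos2\varphi}\Big)^{1/2}
=\frac1{\sqrt3}+\frac{\sqrt3}9\,\nu\cos2\varphi+O(\nu^2).
\]
By (\ref{exp}) it differs from $\{u(e^{-t}\sigma)>0\}$ by a set of area
$O(\epsilon)$. Constants do not contribute to (\ref{ode}). Therefore
\begin{align*}
\dot a&=\frac1{16\pi}\int_\Sigma(3\sigma_1^2-1)+O(\epsilon)
=\gamma+O(|\nu|+\epsilon),\\
\dot b&=\frac3{16\pi}\int_\Sigma(\sigma_3^2-\sigma_2^2)+O(\epsilon)
=\frac\gamma2\,\nu+O(\nu^2+\epsilon),
\end{align*}
and $a\dot\nu=-\frac\gamma2\nu+O(\nu^2+\epsilon)$. Choose $\nu_0\le\frac12$,
and then $\epsilon_0\le1$, so small that $|\nu|\le\nu_0$ and
$\epsilon\le\epsilon_0$ imply
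\[
\dot a\ge\frac\gamma2,\qquad
a\frac{d}{dt}|\nu|\le-\frac\gamma4|\nu|+C\epsilon,\qquad
C\epsilon\le\frac{\gamma\nu_0}8 .
\]
Let $a_0\ge4K/\epsilon_0$, so that $\epsilon(t_1)\le\epsilon_0/2$. Let
$t_2\le\infty$ be the first later time at which $\epsilon=\epsilon_0$. On
$[t_1,t_2)$ the function $a$ increases and $|\nu|<\nu_0$, which gives the
bounds on $A$ there.

If $u(0)=0$, then $t_2=\infty$ and $a$ grows linearly. Thus $\epsilon\to0$ and
$\int^\infty dt/a=\infty$. It follows that $\nu\to0$ and $\dot a\to\gamma$.

If $t_2<\infty$, then for $t\ge t_2$ we have
\[
|u(0)|e^{2t}\ge\tfrac12\epsilon_0a(t_2)e^{2(t-t_2)},\qquad
|A(t)|+K\le Ca(t_2)(1+t-t_2).
\]
By (\ref{exp}), $u$ has no zero on $\partial B_{e^{-t}}$ once
$t-t_2\ge C(\epsilon_0)$, and then $\dot A=0$. So
$|A(t)-A(t_2)|\le C(\epsilon_0)$ for all $t\ge t_2$. It remains to enlarge
$a_0$.
\epf

\section{Main Results}
Let $\eta\in(0,1)$ and $\ell\ge2$; both will be fixed below. Define the core
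and the container by
\[
E=\{\sd\le\delta,\ |y|\le1/2\},\qquad
W=\{\sd\le\ell,\ |y_1|<1,\ |y|<2\}.
\]
Let $\mathcal K$ be the set of non-zero ordered functions $0\le\rho\le1$
supported in the tube. We regard them as $L^1$-functions of $(\theta,y)$, so
that $\mathcal K$ depends on $m$ but not on $L$. For $\rho\in\mathcal K$ let
\[
H=U_\rho+\frac\lambda2r^2-\kappa,\qquad
\hbox{with $\lambda,\kappa\in\R$ determined by }H(x^+)=H(x^-)=0 .
\]
Thus $\lambda=(U_\rho(x^-)-U_\rho(x^+))/(2R)$. We set
\[
\Lambda=\max\big(\eta^2,\sup_WH\big),\qquad
T(L,\rho)=\max\big(\eta\chi_E,\ \chi_Wf(H/\Lambda)\big).
\]

The function $-\partial_zH$ is superharmonic in $\{z>0\}$ and vanishes on the
boundary and at infinity. It is positive there because $\rho\ne0$. In the same
way $-\partial_\theta H$ is superharmonic in the wedge $\{0<\theta<\pi/m\}$.
It is positive there unless $\rho$ is axisymmetric, in which case it vanishes.
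Hence $H$ is ordered, $\{H=0\}$ is a null set, and $T(L,\rho)\in\mathcal K$.

If $L_j\to L$ and $\rho_j\to\rho\ne0$ weakly, then $H_j\to H$ uniformly in the
tube. Since $\{H=0\}$ is null, $T(L_j,\rho_j)\to T(L,\rho)$ a.e. and in $L^1$.
For $L\in[L_0,L_1]$, the values of $T$ lie in the closed convex set of those
$\rho\in\mathcal K$ which are at least $\eta$ on the core belonging to $L_1$.
This set is weakly compact, so $T$ is continuous on it and has relatively
compact range. Theorem \ref{cont} gives:

\begin{pro}[Continua of Fixed Points]\label{fix}
For $10\pi/m\le L_0<L_1$ there is a compact connected set of pairs $(L,\rho)$
with $T(L,\rho)=\rho$ whose projection to the $L$-axis is $[L_0,L_1]$.
\end{pro}

We now study all fixed points with large $R$. ``Large'' will never depend on
$m$ or $L$. Consider a sequence of fixed points with the same $\eta$, with
arbitrary $m_j$ and $\ell_j$, and with $R_j\to\infty$. The gradients
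$\nabla U_{\rho_j}$ are uniformly bounded and uniformly H\"older continuous. On
a bounded set of $(s,y)$, the mass in $\{S<|s'|\le\pi R_j\}$ contributes
$O(1/S)$ to them. In particular $\lambda_jR_j$ and $\Lambda_j$ are bounded, and
$|\nabla H_j|\le C$ in the tube. Along a subsequence, $L_j\to L\in[0,\infty]$,
$\ell_j\to\ell\le\infty$, $\lambda_jR_j\to\beta$, $\Lambda_j\to\Lambda$, and
$\rho_j\to\rho$ weakly-$*$ in the variables $(s,y)$. Moreover
\[
H_j\to H=V_\rho+\beta(y_1-1)\qquad\hbox{in }C^1_{\rm loc}(\R^3).
\]
We call $(\rho,H)$ a \emph{straight limit}. Both functions are ordered, and
$\rho\ge\eta\chi_E$. By the strong maximum principle, $\partial_{y_2}H<0$ for
$y_2>0$. Likewise, either $H$ is independent of $s$ or $\partial_sH<0$ for
$0<s<L$. In particular $\{H=0\}$ is null. So $\rho_j\to\rho$ a.e., and
\begin{equation}\label{lim}
\rho=\max\big(\eta\chi_E,\chi_Wf(H/\Lambda)\big),\quad H(x^\pm)=0,\quad
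\Lambda=\max\big(\eta^2,\sup_WH\big).
\end{equation}
To prove a statement for large $R$, it suffices to prove it for large $j$ along
every sequence which converges in this sense.

\begin{pro}[Symmetry and Removal of the Core]\label{sym}
In every straight limit with $\ell<\infty$ we have $\beta=0$, the function $H$
depends only on $\sd$ and $|y|$, and $\partial_{|y|}H<0$ for $y\ne0$. If $\eta$
is small enough, depending only on $n$, then $\Lambda=H(0)>\eta^2$ and
$f(H/\Lambda)>\eta$ on $E$.
\end{pro}
\pf Choose $e=(\pm1,0)$ such that $\beta y_1=-|\beta|\,y\cdot e$. For $t\ge0$
let $\Pi_t=\{y\cdot e>t\}$, let $x_t$ be the mirror image of $x$ in
$\partial\Pi_t$, and put $w_t(x)=H(x_t)-H(x)$. In $\Pi_t$,
\[
w_t(x)=\int_{\Pi_t}\big(N(x-x')-N(x_t-x')\big)
\big(\rho(x'_t)-\rho(x')\big)\,dx'+2|\beta|(y\cdot e-t),
\]
and the kernel is positive. Let $t_0\ge0$ be the least number such that
$\rho(x_t)\ge\rho(x)$ a.e. in $\Pi_t$ for all $t\ge t_0$. For $t\ge t_0$ the
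function $w_t$ is non-negative and superharmonic in $\Pi_t$. By Hopf's lemma
one of the following holds:
\begin{itemize}
\item[(a)] $w_t>0$ in $\Pi_t$, and $\partial_eH<0$ on $\partial\Pi_t$;
\item[(b)] $\beta=0$, and $\rho$ and $H$ are symmetric in $\partial\Pi_t$.
\end{itemize}

Suppose that (a) holds at $t_0$. Then $t_0>0$, since $H(0,e)=H(0,-e)$. The
quotient $w_t/(y\cdot e-t)$ extends to a continuous function of $(t,x)$, and
for $t=t_0$ it is positive on $\overline{\Pi_t}$. The set $\overline W$ is
compact if $L=\infty$, and compact modulo a period otherwise. Hence $w_t\ge0$
in $W\cap\Pi_t$ for $t$ near $t_0$. The reflection maps $W\cap\Pi_t$ into $W$
and $E\cap\Pi_t$ into $E$. So (\ref{lim}) gives $\rho(x_t)\ge\rho(x)$ in
$\Pi_t$ for these $t$, against the choice of $t_0$.

Thus (b) holds at $t_0$. The density cannot be symmetric in two parallel
planes, so (a) holds for all $t>t_0$. Now $H(0,e)=H(0,-e)$ forces $t_0=0$. We
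have shown that $\beta=0$, that $H$ is even in $y\cdot e$, and that
$\partial_eH<0$ in $\Pi_0$.

It follows that $H\le0$ for $|y_1|\ge1$. Hence (\ref{lim}) remains true when
the condition $|y_1|<1$ is dropped from $W$. Also $H$ is now even in $y$. The
same argument therefore applies to every unit vector $e\in\R^2$, which proves
the first assertion.

In particular $\rho=0$ for $|y|>1$, and Lemma \ref{core} applies to $H=V_\rho$
with $M\ge\eta\pi\delta/2$. For small $\eta$ we get $\Lambda=H(0)>\eta^2$ and
$0<H\le\Lambda$ on $E$. This completes the case $n=0$.

For $n>0$, the function $w(x)=H(\sqrt\Lambda x)/\Lambda$ satisfies
$0\le w\le1=w(0)$ and $-\Delta w=\max(\eta,w^n)$ in $B_{\delta/\sqrt\Lambda}$.
A sequence of straight limits with $\eta\to0$ and $\Lambda\to0$ would
contradict Theorem \ref{liou}. So $\Lambda\ge\Lambda_0(n)>0$ for all small
$\eta$. By Lemma \ref{core}, $M\ge c_0^2\Lambda^2$, and hence
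$H/\Lambda\ge c_0^3\Lambda_0$ on $E$. We take $\eta<f(c_0^3\Lambda_0)$.
\epf

We fix this $\eta$. The next result removes the walls $\sd=\ell$. Their purpose
is to exclude axisymmetric fixed points when $L$ is large.

\begin{pro}[No Long Filaments]\label{long}
There is $\ell\ge2$ such that, for large $R$, every non-axisymmetric fixed
point with $L\ge\ell$ satisfies $H<0$ on
$\{\sd\ge\ell,\ |y_1|\le1,\ |y|\le2\}$.
\end{pro}
\pf Otherwise there are counterexamples with $\ell_j,L_j,R_j\to\infty$. Take a
straight limit, define $\rho$ pointwise by (\ref{lim}), and let
$\rho_\infty(y)=\lim_{s\to\infty}\rho(s,y)$.

\emph{Case 1: $\rho_\infty=0$ a.e.} Then $H$ depends on $s$, so
$H(s,\pm1,0)\le H(1,\pm1,0)<0$ for $s\ge1$. Also $\nabla V_\rho\to0$ in the
tube as $s\to\infty$. So $H(s,\cdot,0)$ differs from an affine function by
$o(1)$ on $[-1,1]$. Hence $H(s_0,\cdot,0)<0$ on $[-1,1]$ for some $s_0$, and
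the same holds for $H_j$ when $j$ is large. Since $H_j$ is ordered and
$\ell_j\to\infty$, it is not a counterexample.

\emph{Case 2: $\rho_\infty(y^*)=2d>0$ at some $y^*$ with $0<y_2^*\le1$.} Fix a
large $S$, and then a large $j$. The constants below depend on neither. We have
$f(H_j/\Lambda_j)\ge d$ at $(3S,y^*)$, and hence at $(s,y_1^*,y_2)$ for
$0\le s\le3S$ and $0\le y_2\le y_2^*$. Put
\[
v=-\partial_sH_j,\qquad Q=\{|s-2S|\le S/4,\ |y|\le2\},\qquad
\alpha=\min_Qv>0 .
\]
Let $s<s'$ lie in the range of $Q$, and let $0<y_2<y_2^*$. Put
$g=H_j(s',\cdot,y_2)/\Lambda_j$ and $\epsilon=\alpha(s'-s)/\Lambda_j$. Then
$H_j(s,\cdot,y_2)/\Lambda_j\ge g+\epsilon$. As $H_j(s,1,y_2)\le H_j(x^+)=0$, we
get $g(1)\le-\epsilon$. Since $|g'|\le C$, we find with $\tau=g(y_1^*)$ that
\begin{align*}
\int_{-1}^1\big(\rho_j(s,y)-\rho_j(s',y)\big)\,dy_1
&\ge c\int_{-\epsilon}^{\tau}\big(f(t+\epsilon)-f(t)\big)\,dt\\
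&=c\int_\tau^{\tau+\epsilon}f\ \ge\ cd\epsilon .
\end{align*}
Integrating in $y_2$, we see that the non-negative measure
$-\Delta v=-\partial_s\rho_j$ gives mass at least $c\alpha(s'-s)$ to the part
of $Q$ between $s$ and $s'$.

The ball of radius $S$ about the point $(2S,0)$ lies in the wedge where $v$ is
positive and superharmonic. Its Green function is at least $c/|x-x'|$ on the
concentric ball of radius $S/2$, which contains $Q$. Therefore
\[
v(s,y)\ge c\alpha\int_{|s'-2S|\le S/4}\frac{ds'}{1+|s-s'|}
\ge c\alpha\log S\qquad\hbox{on }Q .
\]
For large $S$ this contradicts the definition of $\alpha$.
\epf

We fix this $\ell$. A fixed point with $L>\ell$ is positive on $E$ and vanishes
for $\sd>\ell$. So it is not axisymmetric, and Proposition \ref{long} applies
to it.

\begin{pro}[Fixed Points are Figures of Equilibrium]\label{fig}
For large $R$ every fixed point is a figure of equilibrium with
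$D=\{H>0\}\cap\{|y|<2\}$ and $\max\rho=1$. For $|y_1|\le2$, the function
$H(0,y_1,0)$ has the sign of $1-|y_1|$.
\end{pro}
\pf We use Proposition \ref{sym} and the $C^1$-convergence on
$\{|s|\le\delta,\ |y|\le2\}$. For large $R$ they give the sign of $H(0,y_1,0)$,
because $H(x^\pm)=0$. They also give $\Lambda>\eta^2$, $f(H/\Lambda)>\eta$ on
$E$, and $H(0,y)<0$ for $\frac32\le|y|\le2$. Since $H$ is ordered, it is
negative at all points of the tube with $|y_1|>1$ or $|y|\ge\frac32$, and it is
non-positive where $|y_1|=1$. Together with Proposition \ref{long} this shows
that $D\subset W$, that $\rho=f(H/\Lambda)\chi_D$, and that $H=0$ on
$\partial D$. It remains to prove that $\lambda>0$.

Let $L\le\ell$. Testing $\nabla p=\rho\nabla H$ with the divergence-free field
$(x_1,x_2,-2z)$ gives
\[
\lambda\int\rho r^2=\frac1{8\pi}\iint
\frac{|x-x'|^2-3(z-z')^2}{|x-x'|^3}\,\rho(x)\rho(x')\,dx'\,dx .
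\]
In the tube the kernel is at least $-2/|x-x'|$, and it is at least
$1/(2|x-x'|)$ when $|x-x'|\ge10$. Every section of the tube of length $2\ell$
contains mass at least $c$, because $\rho\ge\eta\chi_E$. So the integral in
$x'$ is at least $c\log R-C>0$.

Let $L>\ell$. Then $p$ vanishes on the boundary of the wedge
$\{|\theta|<\pi/m\}$. For the part $D_0$ of $D$ in this wedge,
\[
\lambda\int_{D_0}\rho x_1=-\int_{D_0}\rho\,\partial_{x_1}U_\rho .
\]
The body $D_0$ exerts no net force on itself. For $1\le k<m$, its $k$-th
rotated copy is its mirror image in the vertical plane through
$\{\theta=\pi k/m\}$, and $D_0$ lies on one side of that plane. The attraction
of a mirror image is normal to the mirror, since the tangential part of the
integrand is antisymmetric. So this force is a positive multiple of
$(-\sin\frac{\pi k}m,\cos\frac{\pi k}m,0)$. Its first component is negative for
every $k$, and hence $\lambda>0$.
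\epf

Next we identify where fixed points can leave the axisymmetric class. Let
$H^*(y)$ be the cylindrical Lane--Emden function. It is the radial solution of
$-\Delta H^*=f(H^*/\Lambda^*)$ in $\R^2$ with $H^*(0)=\Lambda^*$, where
$\Lambda^*$ is fixed by requiring the zero to be at $|y|=1$. Let
$\mu^*=f'(H^*/\Lambda^*)/\Lambda^*$. For $n=0$ this means twice the arc length
on the unit circle. Let $-k_n^2$, with $k_n>0$, be the lowest eigenvalue of
$-\Delta-\mu^*$ in $\R^2$. For $n=0$ it is determined by the
Chandrasekhar--Fermi relation $I_0(k)K_0(k)=\frac12$ between modified Bessel
functions.

\begin{pro}[The Critical Wavelength]\label{crit}
If non-axisymmetric fixed points converge to a straight limit which is
independent of $s$, then $L=\pi/k_n$.
\end{pro}
\pf We have $L\le\ell$, and $H=H^*$ by Proposition \ref{sym}. By periodicity
$H_j\to H^*$ in $C^1$, uniformly in the tube. The functions
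$v_j=-\partial_\theta H_j/\sup_{\R^3}|\partial_\theta H_j|$ satisfy
$-\Delta v_j=v_j\mu_j$. Here $\mu_j=f'(H_j/\Lambda_j)\chi_{D_j}/\Lambda_j$ if
$n>0$. If $n=0$, then $\mu_j$ is the surface measure of $\partial D_j$ divided
by $|\nabla H_j|$.

In $\{\frac12\le|y|\le2\}$ we may use $H_j$ as a coordinate in place of $|y|$,
and the Jacobians converge uniformly. In $\{|y|\le\frac12\}$ the densities of
$\mu_j$ converge uniformly. Hence $\mu_j\to ds\otimes\mu^*$ locally weakly, and
$\mu_j(B_t(x))\le Ct^2$ for $t\le1$. The latter bound and $|v_j|\le1$ make the
$v_j$ locally equicontinuous.

By the maximum principle, $v_j=1$ at a point of $\overline{D_j}$ with
$0\le s\le L_j$. Since $v_j=0$ for $s=0$, we conclude that $L>0$. A subsequence
converges to a bounded, odd, $2L$-periodic solution of $-\Delta v=\mu^*v$ which
is non-negative and non-zero in $\{0<s<L\}$. With $k=\pi/L$, the function
$\psi(y)=\int_0^Lv\sin(ks)\,ds$ is bounded, non-negative and non-zero, and
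$(-\Delta-\mu^*)\psi=-k^2\psi$. It decays exponentially, so it is the ground
state. Thus $k=k_n$.
\epf

The shape of a fixed point is decided by the sign of
\[
h=\max\{H(L,y):|y|\le2\}.
\]

\begin{pro}[The Three Shapes]\label{shape}
For large $R$, every fixed point satisfies the following.\\
1) If $h>0$, the figure is regular and $D$ is homeomorphic to an open solid
torus.\\
2) If $h<0$, the figure is regular and $D$ has $m$ components. They are
homeomorphic to open balls and have disjoint closures.\\
3) If $h=0$, then $D$ has $m$ components homeomorphic to open balls. The
closures of neighbouring components meet in exactly one point, and these $m$
points are the only singular points.
\end{pro}
\pf We first prove three claims:
\begin{itemize}
\item[(i)] if $h\ne0$, there is no singular point;
\item[(ii)] if $h=0$, then $H$ has exactly one zero $q$ on the disc
$\{s=L,\ |y|\le2\}$, this point is approached by $D$ from both sides, and its
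rotated copies are the only singular points;
\item[(iii)] if $h>0$, then $\{y_1\in[-2,2]:H(L,y_1,0)>0\}$ is an interval.
\end{itemize}
Take a sequence converging to a straight limit $H$. By Proposition \ref{sym},
the critical points of $H$ lie on $\{y=0\}$. If $H$ is independent of $s$, it
is positive there. Otherwise the critical points have $\sd=0$, where $H>0$, or
$\sd=L$. If $L=\infty$, then $h_j<0$ and $D_j\subset\{\sd\le\ell\}$, and the
claims follow from $C^1$-convergence. They also follow in this way if
$L<\infty$ and $H(L,0)\ne0$, since then $H(L,\cdot,0)$ has either no zero or
two simple zeros.

There remains the case $0<L<\infty$, $H(L,0)=0$. Put
$u(\xi)=H(L+\xi_1,\xi_2,\xi_3)$. The functions $\partial_1u$ and $-\partial_2u$
are positive and superharmonic in $\{0<\xi_1<L\}$ and $\{\xi_2>0\}$,
respectively. By Hopf's lemma and integration,
\begin{equation}\label{hopf}
u(t,0,0)\ge ct^2,\qquad u(0,t,0)\le-ct^2\qquad\hbox{for small }|t| .
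\end{equation}
Let $q_j$ be a point at which $h_j$ is attained. Then $q_j$ lies in $\{z=0\}$,
it converges to $(L,0)$, and $\nabla H_j(q_j)=0$. Let $u_j$ be $H_j$ in
Cartesian coordinates $\xi$ centred at $q_j$, with the axes in the azimuthal,
radial and vertical directions. Then $u_j$ is even in $\xi_1$ and $\xi_3$, and
$u_j\to u$ in $C^1(\overline{B_1})$. We show that in a punctured ball
independent of $j$,
\begin{equation}\label{saddle}
\begin{gathered}
\nabla u_j\ne0,\qquad \xi_1\partial_1u_j>0\hbox{ on the first axis},\\
\xi_2\partial_2u_j<0\hbox{ on the second axis}.
\end{gathered}
\end{equation}
Together with the $C^1$-convergence outside that ball, this gives (i)--(iii).

If $n>0$, the densities are uniformly H\"older continuous, so $u_j\to u$ in
$C^2(B_{1/2})$. Since $\Delta u(0)=0$, symmetry and (\ref{hopf}) show that
$D^2u(0)$ is a positive multiple of $\diag(2,-1,-1)$. This implies
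(\ref{saddle}).

If $n=0$, we apply Lemma \ref{quad} to $u$ and to the $u_j$, with one constant
$K$. For $u$ we have $A=a\,\diag(2,-1,-1)$. For large $t$, monotonicity shows
that $\{u(e^{-t}\sigma)>0\}=\{|\sigma_1|>\tau(t)\}$ with $0<\tau<1$. So
(\ref{ode}) reads $\dot a=(\tau-\tau^3)/4>0$. If $a$ were bounded, (\ref{exp})
would give $|\nabla u|\le C|\xi|$. Then (\ref{hopf}) would keep $\tau$ away
from $0$ and $1$, so that $\dot a\ge c$, a contradiction. Hence $a(t_1)>a_0$
for some $t_1\ge1$. Now $A_j(t_1)\to A(t_1)$ and $u_j(0)\to0$, and
$-\Delta u_j=\chi_{\{u_j>0\}}-2\lambda_j$ in $B_1$. So Lemma \ref{cone} applies
to $u_j$ for large $j$. Its conclusion and (\ref{exp}), used with
$e^{-t}=|\xi|$, yield (\ref{saddle}) for $0<|\xi|\le e^{-t_1}$.

Finally let $P=D\cap\{z=0\}$. As $\partial_zH<0$ for $z>0$, the set $D$ lies
between two continuous graphs over $P$, and it is homeomorphic to
$P\times(-1,1)$. By decreasing $\sd$, every point of $P$ can be moved within
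$P$ to one of the $m$ segments $\{\sd=0,\ |y_1|<1\}\subset P$. If $h\le0$, then
$P$ misses $\{\sd=L\}$, so it consists of $m$ contractible planar domains. If
$h>0$, then $P$ contains a circle about the axis and is connected. A point
outside $P$ can then be moved outside $P$ to $\{\sd=L\}$, and from there, by
(iii), radially into $\{y_1\le-1\}$ or $\{y_1\ge1\}$. So the complement of $P$
has exactly two components, and $P$ is an annulus. Claims (i) and (ii) give the
remaining statements.
\epf

We can now prove the main result.

\begin{theo}[Fission of a Ring]\label{main}
Let $0\le n<5$. For every $m\ge m_0(n)$ there is a closed connected set
$\mathcal S_m\subset\R\times L^1(\R^3)$ of pairs $(R,\rho)$ with the following
properties.\\
1) Each $\rho$ is a figure of equilibrium with the symmetries of a regular
$m$-gonal prism. It has inner radius $R-1$, outer radius $R+1$ and maximal
density $1$.\\
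2) $\mathcal S_m$ contains an axisymmetric ring. The axisymmetric members
satisfy $m/R\to k_n$ as $m\to\infty$.\\
3) $R$ is unbounded on $\mathcal S_m$. As $R\to\infty$, the figure consists of
$m$ detached bodies at the vertices of a regular $m$-gon of radius $R$. After
translation, each converges in $L^1$ to the spherical Lane--Emden star of
radius $1$ and central density $1$ (the unit ball if $n=0$).\\
4) Every member has one of the three shapes of Proposition \ref{shape}, and all
three shapes occur.
\end{theo}
\pf A straight limit with $L=0$ is independent of $s$. So by Proposition
\ref{crit} there is $L_0\in(0,\ell)$ such that, for large $R$, all fixed points
with $L\le L_0$ are axisymmetric. Choose $m_0$ so that this statement and
Propositions \ref{long}, \ref{fig} and \ref{shape} hold for
$R\ge m_0L_0/\pi$.

Fix $m\ge m_0$. Let $\mathcal F$ be the set of fixed points with $L\ge L_0$,
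where we identify $L$ with $R=mL/\pi$. Its intersection with each set
$\{L\le L_1\}$ is compact. The subset $\mathcal A$ of axisymmetric fixed points
is closed and lies in $\{L\le\ell\}$, so it is compact too.

Let $L_1\to\infty$ in Proposition \ref{fix}, and take a Hausdorff limit in the
one-point compactification of $\mathcal F$. We obtain a compact connected set
which contains $\infty$ and meets $\{L=L_0\}\subset\mathcal A$. By Theorem
\ref{cont} 2), there is an unbounded connected subset of
$\mathcal F\setminus\mathcal A$ whose closure meets $\mathcal A$. Let
$\mathcal S_m$ be its closure in $\mathcal F$. Then 1) is Proposition
\ref{fig}.

Every axisymmetric member of $\mathcal S_m$ is a limit of non-axisymmetric
fixed points. A straight limit of such members with $m\to\infty$ is therefore
also a straight limit of non-axisymmetric fixed points, and it is independent
of $s$. Since $m/R=\pi/L$, Proposition \ref{crit} gives 2).

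The function $h$ is continuous on $\mathcal F$. It is positive on $\mathcal A$,
and it is negative for $L>\ell$ by Propositions \ref{long} and \ref{fig}. Hence
it also vanishes somewhere on $\mathcal S_m$, which proves 4).

As $R\to\infty$ with $m$ fixed, every straight limit has $L=\infty$, and
$H\le0$ where $|s|\ge\ell$ or $|y|\ge1$. Thus $\rho=f(H/\Lambda)$ in all of
$\R^3$, the support of $\rho$ is compact, and $H(x)=H(-x)$. The reflection
argument of Proposition \ref{sym} now applies, without $E$ and $W$, to every
direction in $\R^3$. So $H$ is radial. It solves the Lane--Emden equation with
$H(0)=\Lambda$ and has its zero at radius $1$, which determines it uniquely.
This proves 3).
\epf

\begin{cor}[Stars in Conical Contact]\label{contact}
For $0\le n<5$ and $m\ge m_0(n)$ there is a figure of equilibrium consisting of
$m$ congruent bodies, each of which touches each of its two neighbours at one
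point. Every body fills its Roche lobe: each contact point $q$ is a critical
point of $H$, and the body is a component of $\{H>H(q)\}$. In azimuthal, radial
and vertical Cartesian coordinates $\xi$ at $q$, the following holds.\\
1) If $n=0$, then as $\xi\to0$
\[
H(q+\xi)=\frac1{6\sqrt3}\,\log\frac1{|\xi|}\,
\big(2\xi_1^2-\xi_2^2-\xi_3^2+o(|\xi|^2)\big).
\]
So $D$ has the tangent cone $\{\xi_2^2+\xi_3^2<2\xi_1^2\}$, and $U_\rho$ is not
of class $C^{1,1}$.\\
2) If $n>0$, then $D^2H(q)$ is diagonal with signs $(+,-,-)$. So $D$ has a
non-degenerate quadratic tangent cone. It converges to the cone in 1) as
$m\to\infty$.
\end{cor}
\pf Take a member of $\mathcal S_m$ with $h=0$. Every straight limit of such
figures has $0<L\le\ell$ and $H(L,0)=0$. This is the last case in the proof of
Proposition \ref{shape}, so the analysis there applies once $m_0$ is large
enough. Statement 2) follows from the $C^2$-convergence. Statement 1) follows
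from Lemma \ref{cone} with $u(0)=0$, together with (\ref{exp}).
\epf

\section{Open Questions}
We need $m$ to be large because the moving plane argument requires a straight
axis. For small $m$ we cannot exclude additional necks in the radial direction.
In particular, it remains open whether the dumb-bell series of \cite{EHS} joins
the Jacobi ellipsoids to detached binaries. We also do not know whether
$\mathcal S_m$ is a curve, whether it contains only one necklace, or which of
its members are stable within their symmetry class.

\end{document}
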